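\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Kk}{\mathcal K}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\subhead}[1]{\begin{center}\emph{#1}\end{center}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{On the zero-cycles of cubic threefolds over an arbitrary field}

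Let $X\subset\PP^4$ be a smooth cubic threefold over a field $K$, and let $\CH_0(X)$ be its Chow group of zero-cycles. Following Voisin \cite{V2}, we call this group \emph{bounded} if there is an integer $N$ such that, for every extension $F$ of $K$, every zero-cycle of degree at least $N$ on $X_F$ is rationally equivalent to an effective one.

For a curve, this property is a consequence of Riemann--Roch. For del Pezzo surfaces, statements of this kind were proved by Colliot-Th\'el\`ene \cite{CT2}, building on Coray \cite{Co}, and sharpened by Voisin \cite{V1}. In higher dimension, Voisin \cite{V2} showed that Fano hypersurfaces can have unbounded $\CH_0$, and that the least odd degree of a point on a quartic threefold admits no bound. To our knowledge, the question of boundedness was open for cubic threefolds. We answer it here.

We prove (Theorem \ref{main}) that \emph{there is an absolute constant $N$ such that, on every smooth cubic threefold over every field, every zero-cycle of degree at least $N$ is rationally equivalent to an effective cycle.} No rational point is assumed, and the characteristic is arbitrary. In particular, $\CH_0(X)$ is generated by points of uniformly bounded degree (Corollary \ref{cor}). The result has content even for cubics defined over $\C$, since the $\CH_0$ of a very general one is not universally trivial \cite{EGS}. Our constant is not explicit (Remark \ref{ineff}), and we do not obtain the conjecture of Cassels and Swinnerton-Dyer.

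In characteristic zero we prove, more generally, that the classes in $K_0(X_F)$ with a given Hilbert polynomial come from a single family of finite type (Theorem \ref{K0}). This also gives boundedness for one-cycles (Theorem \ref{curves}).

We replace a cycle by a semistable object of the Kuznetsov component of $X$, and we shorten its numerical class by taking extensions with fixed objects. This is possible because the Serre functor raises phases by $5/3$, which is less than $2$. The third Chern class of the resulting object gives back only twice the cycle. To recover the cycle itself we use the Merkurjev--Suslin theorem and the intermediate Jacobian. The idea of moving zero-cycles through moduli of sheaves is used for surfaces in \cite{V1}. Euclidean algorithms on numerical classes appear in King--Schofield \cite{KS} for curves, and in Li--Lin--Pertusi--Zhao \cite{LLPZ}, who use extensions to compare moduli spaces on a complex cubic threefold.

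\section{Preliminaries}

Except in Theorem \ref{main} and Corollary \ref{cor}, $k\subset\C$ is a field finitely generated over $\Q$, and $X$ is a smooth cubic threefold over $k$. We write $H$ for the hyperplane class, so that $H^3$ is an effective zero-cycle of degree $3$. We call a field $F$ with $k\subset F\subset\C$ \emph{full} if $\C$ is algebraic over $F$.

\subhead{The Kuznetsov component}

For an extension $F$ of $k$, put
$$
\Dd_F=\{E\in D^b(X_F)\ ;\ H^*(E)=H^*(E(-1))=0\}.
$$
There is a semiorthogonal decomposition $D^b(X_F)=\langle\Dd_F,\Oo,\Oo(1)\rangle$, hence
\begin{equation}\label{dec}
K_0(X_F)=K_0(\Dd_F)\oplus\Z[\Oo]\oplus\Z[\Oo(1)].
\end{equation}
Let $S$ be the Serre functor of $\Dd_F$. Its inverse sends $E$ to the left mutation of $E(2)[-3]$ through $\langle\Oo,\Oo(1)\rangle$, so it commutes with extension of scalars. Let $\Lambda$ be the numerical Grothendieck group of $\Dd_\C$, with its Euler form $\chi$. A numerical class on $X$ is determined by its Hilbert polynomial.

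We use the following known results.

\begin{theorem}\label{known}
\begin{itemize}
\item[(a)] \emph{(\cite{Ku}, \cite{BMMS})} The lattice $\Lambda$ has rank $2$, the form $v\mapsto\chi(v,v)$ is negative definite, and $S^3\cong[5]$ on $\Dd_\C$.
\item[(b)] \emph{(\cite{BLMS}, \cite{PY})} There is a Bridgeland stability condition $\sigma$ on $\Dd_\C$ whose central charge is an isomorphism $Z:\Lambda\otimes\R\to\C$. Its heart is the intersection of $\Dd_\C$ with a double tilt of $\mathrm{Coh}(X_\C)$, both tilts being defined by slope functions that depend only on the Hilbert polynomial.
\item[(c)] \emph{(\cite{PY})} The functor $S$ preserves $\sigma$ up to the action of $\widetilde{GL}{}_2^+(\R)$, and the ideal sheaves of lines are $\sigma$-stable.
\item[(d)] \emph{(\cite[\S\S21, 26]{BLMNPS})} The $\sigma$-semistable objects with a given class in $\Lambda$ and a given phase form a bounded family.
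\end{itemize}
\end{theorem}

By (b), conjugation by $\mathrm{Aut}(\C/k)$ preserves semistability and phases. Acting by $\widetilde{GL}{}_2^+(\R)$, we assume from now on that $|Z(v)|^2=-\chi(v,v)$. We write $\phi(E)$ for the phase of a semistable object, so that $Z(E)\in\R_{>0}\,e^{i\pi\phi(E)}$. The next lemma is the description of $\Lambda$ used in \cite{LLPZ}.

\begin{lemma}\label{euler}
If $A$ and $B$ are semistable, then $SA$ is semistable of phase $\phi(A)+5/3$, and
$$
\chi(B,A)=-\frac2{\sqrt3}\,|Z(A)|\,|Z(B)|\,
\cos\pi\Big(\phi(A)-\phi(B)+\frac16\Big).
$$
\end{lemma}

\begin{proof}
Identify $\Lambda\otimes\R$ with $\C$ by $Z$. The functor $S$ preserves $\chi$, and it preserves the orientation by (c). It therefore acts as a rotation, and adds a constant to all phases. This constant is $5/3$ because $S^3=[5]$.

A real bilinear form on $\C$ with $\chi(v,v)=-|v|^2$ can be written $\chi(v,w)=\mathrm{Re}(c\,\bar vw)$ with $\mathrm{Re}\,c=-1$. Serre duality $\chi(v,w)=\chi(w,e^{5\pi i/3}v)$ gives $c=e^{\pi i/3}\bar c$. Thus $c=-\frac2{\sqrt3}e^{\pi i/6}$.
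\end{proof}

\begin{corollary}\label{ext}
If $A$ and $B$ are semistable and $0<\phi(B)-\phi(A)<2/3$, then $\Ext^1(B,A)\neq0$.
\end{corollary}

\begin{proof}
Comparing phases, we have $\Ext^i(B,A)=0$ for $i\le0$, and $\Ext^i(B,A)=\Hom(A[i],SB)^*=0$ for $i\ge3$. The lemma gives $\chi(B,A)<0$.
\end{proof}

For $F\subset\C$ and $E\in\Dd_F$, semistability, phases and $Z(E)$ always refer to $E_\C$.

\begin{lemma}\label{HN}
If $F$ is full and $E\in\Dd_F$, the Harder--Narasimhan filtration of $E_\C$ is defined over $F$.
\end{lemma}

\begin{proof}
Fix $\phi\in\R$, and let $E'\to E_\C\to E''$ be the triangle in which $E'$ has phases $>\phi$ and $E''$ has phases $\le\phi$. It suffices to descend this triangle. Since $F$ is full, it is defined over a finite Galois extension $F'$ of $F$, say of degree $n$. Pushing forward by $p:X_{F'}\to X_F$ gives a triangle
$$
p_*E'\to E^{\oplus n}\to p_*E''.
$$
Over $\C$ the outer terms are direct sums of conjugates of $E'$ and of $E''$. They therefore have phases $>\phi$ and $\le\phi$ respectively, and $\Hom(p_*E',p_*E''[i])=0$ for $i\le0$.

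It follows that the projector of $E^{\oplus n}$ onto its first factor extends uniquely to an endomorphism of the triangle, and that this endomorphism is idempotent. Idempotents split in $D^b(X_F)$, and the image is the required triangle over $F$.
\end{proof}

\subhead{Chow groups and $K_0$}

Let $K^{(i)}\subset K_0(X_F)$ be the subgroup generated by sheaves supported in codimension at least $i$. The map $\cl:\CH^i(X_F)\to K^{(i)}/K^{(i+1)}$, $[Y]\mapsto[\Oo_Y]$, is surjective, and
\begin{equation}\label{RR}
c_i\circ\cl=(-1)^{i-1}(i-1)!\qquad(i\ge1),
\end{equation}
see \cite[\S\S15.1, 15.3]{Fu}. The derived dual $\xi\mapsto\xi^\vee$ acts on $K^{(i)}/K^{(i+1)}$ by $(-1)^i$. Note that $K^{(4)}=0$.

Over an algebraically closed extension of $k$, the algebraically trivial classes in $\CH^2$ form the group of points of an abelian variety $J$ of dimension $5$, and families of such cycles induce morphisms to $J$ (Murre \cite{Mu}, Beauville \cite{Be}).

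Let $NH^3(X_F)$ be the kernel of $H^3_{\text{\'et}}(X_F,\Z/2)\to H^3(F(X),\Z/2)$. The theorems of Bloch--Ogus and Merkurjev--Suslin give an exact sequence, compatible with extensions of $F$ (see \cite[\S3]{CT1}):
\begin{equation}\label{MS}
0\to H^1(X_F,\Kk_2)/2\to NH^3(X_F)\to\CH^2(X_F)[2]\to0 .
\end{equation}
For $b\in F^*$, let $(H,b)\in H^1(X_F,\Kk_2)$ be the class of a smooth hyperplane section with the constant function $b$. Its image in $NH^3(X_F)$ is $(b)\cup H$. The next proof is a standard kind of application of (\ref{MS}); compare \cite{CTR}.

\begin{proposition}\label{inj}
Let $F$ be an extension of $k$, with algebraic closure $\bar F$.
\begin{itemize}
\item[(i)] Every element of the kernel of $\CH^2(X_F)\to\CH^2(X_{\bar F})$ has finite odd order.
\item[(ii)] The map $\cl:\CH_0(X_F)\to K_0(X_F)$ is injective.
\end{itemize}
\end{proposition}

\begin{proof}
The group $H^3(X_{\bar F},\Z/2)$ has order $2^{10}$, and $\CH^2(X_{\bar F})[2]$ contains $J[2]$, which has the same order. By (\ref{MS}), the map $NH^3(X_{\bar F})\to\CH^2(X_{\bar F})[2]$ is therefore bijective.

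We claim that an element $u\in NH^3(X_F)$ with trivial image in $\CH^2(X_{\bar F})$ has the form $(b)\cup H$. By what precedes, $u$ vanishes in $H^3(X_{\bar F},\Z/2)$. We have $H^1(X_{\bar F},\Z/2)=0$ and $H^2(X_{\bar F},\Z/2)=\Z/2\cdot H$. The Hochschild--Serre spectral sequence then gives
$$
u=a+(b)\cup H,\qquad a\in H^3(F,\Z/2),\quad b\in F^* .
$$
Both $u$ and $(b)\cup H$ vanish on a dense open subset of $X_F$, hence so does $a$. Cutting with a general line shows that this open set has a closed point of degree $1$ or $3$. Corestriction gives $a=0$, which proves the claim.

(i) The kernel is torsion, by the usual norm argument. An element of the kernel killed by $2$ lifts to some $u$ as in the claim. Since $(b)\cup H$ comes from $H^1(X_F,\Kk_2)$, this element is zero.

(ii) In the Brown--Gersten--Quillen spectral sequence \cite{Qu}, the kernel of $\cl$ is produced by the differential $d_2$ from $H^1(X_F,\Kk_2)$ and the differential $d_3$ from $H^0(X_F,\Kk_1)=F^*$. The second is zero, because constants lift to $K_1(X_F)$. The first factors through $H^1(X_F,\Kk_2)/2$, because the kernel of $\cl$ is killed by $2$ according to (\ref{RR}). By (\ref{MS}) and the claim, this quotient consists of the classes $(H,b)$. These come from $K_1$ of a hyperplane section, so $d_2$ vanishes on them.
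\end{proof}

\section{Construction of semistable objects of bounded class}

In this section $F$ is a full field. We denote by $\Ss_F\subset K_0(\Dd_F)$ the set of classes of nonzero semistable objects of $\Dd_F$. These are classes in the Grothendieck group itself, not merely numerical classes. Taking direct sums and shifts shows that $\Ss_F$ is stable under multiplication by nonzero integers.

\begin{proposition}\label{glue}
Let $E\in\Dd_F$ be a nonzero object whose phases lie in a closed interval $I$ of length less than $2/3$. Then $[E]\in\Ss_F$.
\end{proposition}

\begin{proof}
Among the objects of $\Dd_F$ with the same class as $E$ and with phases in $I$, choose one whose Harder--Narasimhan polygon has least area. This is possible because the vertices lie in the lattice $Z(\Lambda)$. Let $E_1,\dots,E_n$ be its Harder--Narasimhan factors, of phases $\phi_1>\dots>\phi_n$. They are defined over $F$ by Lemma \ref{HN}.

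Suppose that $n\ge2$. Since Ext groups commute with extension of scalars, Corollary \ref{ext} provides a triangle
$$
E_2\to E'\to E_1
$$
over $F$ which does not split over $\C$. The object $E'\oplus E_3\oplus\dots\oplus E_n$ has the same class as $E$. The phases of $E'$ lie in $[\phi_2,\phi_1]$. The new polygon is thus obtained from the old one by replacing the first two edges with a convex path inside the triangle they span. By minimality the polygon is unchanged. So the Harder--Narasimhan filtration of $E'_\C$ has the form
$$
E_1'\to E'_\C\to E_2',\qquad\phi(E_i')=\phi_i,\quad Z(E_i')=Z(E_i).
$$

Let $M$ be the kernel of the composite $E_1'\to E'_\C\to(E_1)_\C$ in the abelian category of semistable objects of phase $\phi_1$. The map $M\to E'_\C$ factors through $(E_2)_\C$, so it is zero. Then $M\to E_1'$ factors through $E_2'[-1]$, so it is zero as well, and $M=0$. As $Z(E_1')=Z(E_1)$, the composite is an isomorphism. This splits the triangle, a contradiction. Hence $n=1$.
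\end{proof}

By the angle between two classes we mean the angle, in $[0^\circ,180^\circ]$, between their central charges.

\begin{corollary}\label{sum}
If $\kappa,\kappa'\in\Ss_F$ make an angle less than $120^\circ$, then $\kappa+\kappa'\in\Ss_F$.
\end{corollary}

\begin{proof}
Represent them by semistable objects. After an even shift, which does not change the class, their phases differ by less than $2/3$. Apply the proposition to their direct sum.
\end{proof}

\begin{notation}
Choose a line $\ell\subset X_{k'}$, with $k'$ finite over $k$, and let $A\in\Dd_k$ be the direct image on $X$ of its ideal sheaf. Then $A_\C$ is the sum of the ideal sheaves of the conjugates of $\ell$, so $A$ is semistable. Put
$$
a_1=[A],\qquad a_2=[S^{-1}A]+[S^{-2}A],\qquad
\Gamma=\Z a_1+\Z a_2\subset K_0(\Dd_k).
$$
By Lemma \ref{euler}, $Z(a_2)=i\sqrt3\,Z(a_1)$. Hence $Z$ maps $\Gamma$ isomorphically onto a lattice in $\C$. We use the same letters for elements of $\Gamma$ and for their images over $F$.
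\end{notation}

\begin{lemma}\label{coset}
Every nonzero element of $\Gamma$ lies in $\Ss_F$, and every coset of $\Gamma$ in $K_0(\Dd_F)$ meets $\Ss_F$.
\end{lemma}

\begin{proof}
The two terms of $a_2$ make an angle of $60^\circ$, so $a_2\in\Ss_F$ by Corollary \ref{sum}. Nonzero multiples of $a_1$ and of $a_2$ make an angle of $90^\circ$. The same corollary gives the first assertion.

By Lemma \ref{HN}, every element of $K_0(\Dd_F)$ is a sum of elements of $\Ss_F$. It is therefore enough to show that $\kappa+\kappa'+\Gamma$ meets $\Ss_F$ whenever $\kappa,\kappa'\in\Ss_F$. The directions of a lattice are dense, so some nonzero $\gamma\in\Gamma$ makes an angle less than $120^\circ$ with both $\kappa$ and $\kappa'$. Then $\kappa+n\gamma\in\Ss_F$ for all $n>0$. For $n$ large, this class makes an angle less than $120^\circ$ with $\kappa'$. Thus $\kappa+n\gamma+\kappa'\in\Ss_F$.
\end{proof}

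Corollary \ref{sum} allows obtuse angles, and we now use them to shorten a class.

\begin{proposition}\label{short}
There is a constant $\rho$, independent of $F$, such that every coset of $\Gamma$ in $K_0(\Dd_F)$ contains an element $\kappa\in\Ss_F$ with $|Z(\kappa)|\le3\rho$.
\end{proposition}

\begin{proof}
By compactness of the circle, there are nonzero $\gamma_1,\dots,\gamma_r\in\Gamma$ such that every direction in $\C$ makes an angle strictly between $100^\circ$ and $120^\circ$ with some $Z(\gamma_j)$. Let $\rho=\max_j|Z(\gamma_j)|$.

Given a coset, choose in it an element $\kappa\in\Ss_F$ with $|Z(\kappa)|$ minimal. It exists by Lemma \ref{coset} and the discreteness of $Z(\Lambda)$. Choose $\gamma=\gamma_j$ as above for the direction of $Z(\kappa)$. Then $\kappa+\gamma\in\Ss_F$, and so
$$
|Z(\kappa)|^2\le|Z(\kappa+\gamma)|^2
\le|Z(\kappa)|^2+|Z(\gamma)|^2-2\,|Z(\kappa)|\,|Z(\gamma)|\sin10^\circ .
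$$
Since $2\sin10^\circ>1/3$, we get $|Z(\kappa)|\le3\rho$.
\end{proof}

If $\xi$ is the class of a perfect complex on $X\times T$ and $t\in T(F)$, we write $\xi_t\in K_0(X_F)$ for its pull-back.

\begin{theorem}\label{K0}
For every polynomial $P$ there are a $k$-scheme $T$ of finite type and a class $\xi\in K_0(X\times T)$ with the following property. For every full field $F$, every class in $K_0(X_F)$ with Hilbert polynomial $P$ is equal to $\xi_t$ for some $t\in T(F)$.
\end{theorem}

\begin{proof}
Let $\kappa$ be such a class. By (\ref{dec}) and Proposition \ref{short},
$$
\kappa=[E]-\gamma+n_0[\Oo]+n_1[\Oo(1)],
$$
where $\gamma\in\Gamma$ and $E\in\Dd_F$ is semistable, with $|Z(E)|\le3\rho$ and $0<\phi(E)\le2$. The integers $n_0,n_1$ and the number $Z(E)-Z(\gamma)$ are determined by $P$. Hence $\gamma$, the numerical class of $E$ and its phase belong to finite sets which do not depend on $F$.

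By Theorem \ref{known}(d), the objects $E_\C$ lie in one bounded family. Stratifying its base so that the cohomology sheaves become flat, we see that their cohomology sheaves also lie in a bounded family. Let $G^+$ and $G^-$ be the sums of the even and of the odd cohomology sheaves of $E$. They are defined over $F$, and $[E]=[G^+]-[G^-]$. Their Hilbert polynomials $P^\pm$ belong to a fixed finite set, and they are $m$-regular for a fixed $m$.

Regularity is unaffected by extension of scalars, so $G^\pm$ is a quotient of $\Oo(-m)^{P^\pm(m)}$ over $F$. It thus defines an $F$-point of a Quot scheme $Q^\pm$ over $k$. Let $T$ be the disjoint union of the products $Q^+\times Q^-$ over the finitely many triples $(\gamma,P^+,P^-)$. The universal quotients $\mathcal G^\pm$ are flat over $T$, hence perfect. We take $\xi=[\mathcal G^+]-[\mathcal G^-]-\gamma+n_0[\Oo]+n_1[\Oo(1)]$.
\end{proof}

\section{Effectivity of cycles of large degree}

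It remains to pass from $K_0$ to cycles. Let us say that a class in a Chow group has \emph{size at most $B$} if it is the difference of two effective cycles of degree at most $B$.

\begin{proposition}\label{half}
Let $T$ be a $k$-scheme of finite type and $\xi\in K_0(X\times T)$. There is an integer $B$ with the following property. If $k\subset F\subset\C$, $t\in T(F)$ and $z\in\CH_0(X_F)$ satisfy $\cl(z)=\xi_t$, then $z$ has size at most $B$.
\end{proposition}

\begin{proof}
By noetherian induction, we may assume that $T$ is integral and smooth, and it suffices to prove the statement over some dense open subset. We may also assume that at least one triple $(F,t,z)$ exists. Let $\eta$ be the generic point of $T$. Then $\xi_\eta$ has rank zero and, since $\mathrm{Pic}(X_\eta)=\Z H$, trivial determinant. So $\xi_\eta\in K^{(2)}$.

Consider
$$
\Sigma=\{t\in T(\C)\ ;\ c_2(\xi_t)=0\text{ in }\CH^2(X_\C)\}.
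$$
On each connected component of $T_\C$, this set is empty or is a fibre of a morphism to $J$. It is therefore Zariski closed. It is also stable under $\mathrm{Aut}(\C/k)$, so it comes from a closed subset of $T$. All the points $t$ of the statement belong to $\Sigma$. If $\Sigma\ne T(\C)$, the statement is thus empty on a dense open subset.

Suppose that $\Sigma=T(\C)$, and embed $k(\eta)$ in $\C$ over $k$. The class $c_2(\xi_\eta)$ vanishes over $\C$, hence, by specialization, over the algebraic closure of $k(\eta)$. By Proposition \ref{inj}(i) it is killed by an odd integer $2e+1$. By (\ref{RR}), $(2e+1)\xi_\eta\in K^{(3)}$. We also have $\xi_\eta-\xi_\eta^\vee\in K^{(3)}$, since duality is the identity on $K^{(2)}/K^{(3)}$. Put
$$
\theta=(2e+1)\,\xi-e\,(\xi-\xi^\vee)\in K_0(X\times T).
$$
Then $\theta_\eta=\sum n_i[\Oo_{w_i}]$ for some closed points $w_i$ of $X_\eta$.

The group $K_0(X_\eta)$ is the direct limit of the groups $K_0(X\times U)$ over the dense open subsets $U\subset T$. For $U$ small enough, the closures $W_i$ of the $w_i$ in $X\times U$ are therefore finite and flat over $U$, and
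$$
\theta|_{X\times U}=\sum n_i[\Oo_{W_i}].
$$
Now let $t\in U(F)$ with $\xi_t=\cl(z)$. Then $\xi_t^\vee=-\cl(z)$, so $\theta_t=\cl(z)$. On the other hand, flatness gives $\theta_t=\cl\big(\sum n_i[W_{i,t}]\big)$. Proposition \ref{inj}(ii) yields $z=\sum n_i[W_{i,t}]$, which has size at most $\sum|n_i|\deg w_i$.
\end{proof}

\begin{lemma}\label{resid}
Let $F$ be an extension of $k$ and $i\in\{2,3\}$. If $z\in\CH^i(X_F)$ has size at most $B$, then $z+jH^i$ is effective for all $j\ge B^i$.
\end{lemma}

\begin{proof}
An integral subscheme $Y\subset X_F$ of codimension $i$ and degree $d$ is cut out set-theoretically by forms of degree $d$. As $F$ is infinite, $i$ general such forms cut $X_F$ in a subscheme of codimension $i$ having $Y$ as a component. Hence $d^iH^i-[Y]$ is effective. Apply this to the components of the negative part of $z$, repeated according to their multiplicities.
\end{proof}

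\begin{proposition}\label{fixed}
There is an integer $N(X)$ such that, for every extension $F$ of $k$, every class of degree at least $N(X)$ in $\CH_0(X_F)$ is effective.
\end{proposition}

\begin{proof}
Suppose first that $F$ is full. Apply Theorem \ref{K0} to the constant polynomials $0$, $1$ and $2$, and then apply Proposition \ref{half}. We obtain an integer $B$, independent of $F$, such that every class of degree $0$, $1$ or $2$ has size at most $B$. A class of degree at least $3B^3$ can be written $z+jH^3$ with $\deg z\in\{0,1,2\}$ and $j\ge B^3$. It is effective by Lemma \ref{resid}. We put $N(X)=3B^3$.

In general, a given cycle is defined over a subfield $F_0\subset F$ finitely generated over $k$. Embed $F_0$ in $\C$ over $k$, and adjoin a transcendence basis of $\C$ over $F_0$. The resulting field is full. A cycle of degree at least $N(X)$ therefore becomes rationally equivalent to an effective one over a purely transcendental extension $F_0(u_1,\dots,u_n)$. Specialization of Chow groups \cite[\S20.3]{Fu} preserves effectivity, and specializing the $u_i$ one at a time gives the result over $F_0$.
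\end{proof}

\begin{theorem}\label{main}
There is an integer $N$ such that, for every field $K$ and every smooth cubic threefold $Y\subset\PP^4_K$, every zero-cycle of degree at least $N$ on $Y$ is rationally equivalent to an effective cycle.
\end{theorem}

\begin{proof}
Let $X$ be the generic cubic threefold over the field $k=\Q(u_1,\dots,u_{35})$ generated by its coefficients, and let $N=N(X)$.

Choose a complete discrete valuation ring $R$ of characteristic zero with residue field $K$, for example $K[[t]]$ in characteristic zero and a Cohen ring otherwise. Let $F$ be its fraction field. Every element of $K$ has uncountably many lifts to $R$. We can therefore lift the coefficients of an equation of $Y$ to elements algebraically independent over $\Q$. This gives an embedding $k\subset F$ and a smooth projective $R$-scheme $\mathcal Y$, with special fibre $Y$ and generic fibre $X_F$.

Let $y$ be a closed point of $Y$. Lift a regular system of parameters of $\Oo_{Y,y}$ to $f_1,f_2,f_3\in\Oo_{\mathcal Y,y}$. The ring $\Oo_{\mathcal Y,y}/(f_1,f_2,f_3)$ is flat and quasi-finite over $R$, hence finite since $R$ is henselian. Its spectrum is a closed subscheme of $\mathcal Y$ with special fibre $y$.

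So every zero-cycle $z$ on $Y$ is the specialization of a zero-cycle of the same degree on $X_F$. If $\deg z\ge N$, the class of the latter is effective by Proposition \ref{fixed}. Its specialization, the class of $z$, is then effective too.
\end{proof}

\begin{corollary}\label{cor}
For every smooth cubic threefold $Y$ over a field, $\CH_0(Y)$ is generated by the closed points of degree at most $N+2$. In particular, if $Y$ has a closed point of degree prime to $3$, it has such a point of degree at most $N+2$.
\end{corollary}

\begin{proof}
We may take $N\ge1$. Adding a multiple of $H^3$ brings the degree of any class into $\{N,N+1,N+2\}$, and $H^3$ is itself a sum of points of degree at most $3$.
\end{proof}

\begin{remark}
Engel, de Gaay Fortman and Schreieder \cite{EGS} proved that a very general complex cubic threefold has no integral decomposition of the diagonal. Together with Theorem \ref{main}, this gives rationally connected complex varieties whose $\CH_0$ is bounded without being universally trivial.
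\end{remark}

\begin{remark}\label{ineff}
The descent of Section 2 is quantitative, but the noetherian induction in Proposition \ref{half} gives no value for $B$. This is why we obtain no value for $N$.
\end{remark}

We return to a fixed cubic $X$ over $k$, and treat one-cycles.

\begin{theorem}\label{curves}
There is an integer $N_1(X)$ such that, for every extension $F$ of $k$, every one-cycle of degree at least $N_1(X)$ on $X_F$ is rationally equivalent to an effective cycle.
\end{theorem}

\begin{proof}
As in Proposition \ref{fixed}, we may assume that $F$ is full. By Lemma \ref{resid}, it suffices to bound the size of a one-cycle $z=\sum n_i[C_i]$ of degree $0$, $1$ or $2$. Choose $j\in\Z$ so that
$$
\kappa=\sum n_i[\Oo_{C_i}]+j\cl(H^3)
$$
has Euler characteristic $0$, $1$ or $2$. There are nine possibilities for the Hilbert polynomial of $\kappa$. Theorem \ref{K0} thus gives $T$ and $\xi$, independent of $F$ and $z$, and a point $t\in T(F)$ with $\kappa=\xi_t$. By (\ref{RR}), $z=-c_2(\xi_t)$.

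By generic flatness and noetherian induction, $T$ is a finite union of smooth locally closed subsets $U$ on each of which $c_2(\xi|_{X\times U})$ is represented by a cycle with components flat over $U$. The fibres of these components have constant degree. This bounds the size of $z$.
\end{proof}

\end{document}
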